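\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
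\newcommand{\defn}[1]{\textbf{#1}}

\title{Flag varieties, Lusztig varieties, diagonals, and syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fulton asked whether Green's theorem on the syzygies of Veronese embeddings extends to all rational homogeneous varieties. We show that it does, in every Lie type, in every characteristic, and for every ample weight: a line bundle on $G/P$ of degree at least $d$ on all curves satisfies property $N_d$, and so does its restriction to any Schubert variety. Over $\CC$, for $d\geq 2$, we obtain $N_{d+1}$. We prove this last bound also for unions of Richardson varieties in $G/B$ and for Lusztig varieties of the expected dimension, including the regular Hessenberg varieties of type $A$. These bounds come from two comparison theorems that apply to every row of the Betti table.
\end{abstract}

\maketitle
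\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Overview}

An ample line bundle $L$ on a projective scheme $Y$ over a field $\kk$ has the \defn{section ring}
\[ R(Y,L):=\kk\oplus\bigoplus_{n\geq 1}H^0(Y,L^n). \]
Following Green and Lazarsfeld, $L$ has \defn{property $N_p$} if this ring is generated in degree one and, for $1\le i\le p$, its minimal $i$th syzygies all have degree $i+1$. Thus $N_1$ says that the ideal of $Y$ is generated by quadrics, and $N_2$ adds that the relations among these quadrics are generated by linear ones.

Green \cite{Gr} proved that $\cO(d)$ on a projective space satisfies $N_d$, whatever the dimension. General theorems, such as that of Ein--Lazarsfeld \cite{EL}, require an amount of positivity that grows with the dimension. Fulton asked what happens for the flag varieties $G/P$ (see \cite[\S4]{EL} and \cite{Man}). Manivel \cite{Man} showed that $d$th powers of ample bundles satisfy $N_d$ in type $A$, and Jiang \cite{Jia} extended this to many flag varieties of types $B$, $C$, $D$ and $G_2$. For products of projective spaces there is a bound for every ample bundle, found by Hering--Schenck--Smith and improved by Bruns--Conca--R\"omer.

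\begin{theorem}[{\cite{HSS}, \cite[\S6]{BCR}}]\label{thm:prior}
Let $d_1,\dots,d_r$ be positive integers with minimum $d$. The bundle $\cO(d_1,\dots,d_r)$ on $\PP^{n_1}\times\dots\times\PP^{n_r}$ satisfies $N_d$. If the characteristic is $0$ or greater than $d+1$, it satisfies $N_{d+1}$.
\end{theorem}

We prove such bounds for all flag varieties, and for several families of their subvarieties, many of which are singular or reducible.

\subsection{Syzygies of flag and Schubert varieties}

Let $G$ be a simply connected semisimple group over an algebraically closed field $\kk$, with Borel subgroup $B$ and Weyl group $W$. Let $P\supseteq B$ be a proper parabolic subgroup. Number the fundamental weights so that $\omega_1,\dots,\omega_r$ are those that extend to $P$. The ample bundles on $G/P$ are the $L_\lambda$ with $\lambda=d_1\omega_1+\dots+d_r\omega_r$ and all $d_i\geq1$. Put
\[ d(\lambda):=\min(d_1,\dots,d_r). \]
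This is the least degree of $L_\lambda$ on a curve in $G/P$.

\begin{mainthm}\label{main:flag}
Let $X\subseteq G/P$ be a Schubert variety, for example $G/P$ itself. Let $L_\lambda$ be ample on $G/P$ and let $d=d(\lambda)$.
\begin{enumerate}
\item In every characteristic, $L_\lambda|_X$ satisfies $N_d$.
\item If $d\geq2$ and the characteristic is $0$ or greater than $d+1$, then $L_\lambda|_X$ satisfies $N_{d+1}$.
\end{enumerate}
In particular, a tensor product of any $p$ ample bundles on $G/P$ satisfies $N_p$.
\end{mainthm}

When $L_\lambda$ is itself a $d$th power, the theorem can also be obtained by applying \cite[\S5]{BCR} to the Koszul rings of Inamdar--Mehta and Bezrukavnikov \cite{IM,Bez}. We have not seen this recorded, but that case should be credited to those authors. Their combination does not reach a weight such as $d\omega_1+(d+1)\omega_2$, which is not a multiple of any other.

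Theorem \ref{main:flag} follows from a comparison of Betti tables. Let $\reg_p(Y,L)$ be the largest $q$ such that $R(Y,L)$ has a minimal $i$th syzygy of degree $i+q$ for some $0\le i\leq p$.

\begin{mainthm}\label{main:compare}
In the setting of Theorem \ref{main:flag}, let $\PP$ be the product of the projective spaces to which $X$ is mapped by $L_{\omega_1},\dots,L_{\omega_r}$. If $d(\lambda)\geq2$, then for every $p$,
\[ \reg_p(X,L_\lambda)\ \leq\ \reg_p\big(\PP,\cO(d_1,\dots,d_r)\big). \]
\end{mainthm}

So for $d\geq2$, any improvement of Theorem \ref{thm:prior} applies to all flag and Schubert varieties.

\subsection{Syzygies of Richardson and Lusztig varieties}

Now take $P=B$. A \defn{Richardson variety} is a nonempty intersection $X_u^v=X_u\cap X^v$, where $X^v=\overline{BvB}/B$, $X_u=\overline{B_-uB}/B$, and $B_-$ is the opposite Borel subgroup. For $w\in W$ and $g\in G$, the \defn{Lusztig variety} is
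\[ \cY_w(g):=\{hB\in G/B : h^{-1}gh\in\overline{BwB}\}. \]
We give it the scheme structure defined by this condition, which need not be reduced. Its expected dimension is $\ell(w)$.

\begin{mainthm}\label{main:sub}
Let $\kk=\CC$, and let $Y\subseteq G/B$ be either
\begin{enumerate}
\item a nonempty reduced union of Richardson varieties, or
\item a Lusztig variety $\cY_w(g)$ of dimension $\ell(w)$.
\end{enumerate}
If $d=d(\lambda)\geq2$, then $R(Y,L_\lambda)$ is a quotient of $R(G/B,L_\lambda)$, and for every $p$,
\[ \reg_p(Y,L_\lambda)\ \leq\ \reg_p(G/B,L_\lambda). \]
In particular, $L_\lambda|_Y$ satisfies $N_{d+1}$.
\end{mainthm}

Case (2) includes every $\cY_w(g)$ with $g$ regular semisimple \cite[Theorem 1.1]{BHL}. It also includes the regular Hessenberg varieties of type $A$, such as the Peterson variety (Corollary \ref{cor:hess}). Brosnan--Hong--Lee \cite{BHL} proved that ample bundles on regular semisimple Lusztig varieties have no higher cohomology. We know of no earlier bound on their higher syzygies that is independent of the rank.

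In \S\ref{sec:linear} we recall how a linear resolution transfers syzygy bounds to a quotient ring. In \S\ref{sec:flag} we produce such resolutions algebraically and prove Theorems \ref{main:flag} and \ref{main:compare}. In \S\ref{sec:lc} we produce them geometrically, from log canonical pairs, and in \S\ref{sec:sub} we deduce Theorem \ref{main:sub}. We do not determine in general the largest $p$ for which $N_p$ holds; \S\ref{sec:index} gives upper bounds, some exact values, and a conjecture.

\section{Linear quotients and Betti tables}\label{sec:linear}

Algebras in this section are commutative, graded, and finitely generated in degree one over $\kk$. For a finitely generated graded module $N$ over such an algebra $A$, put
\[ t_i^A(N):=\sup\{j:\Tor_i^A(N,\kk)_j\neq0\}, \]
which is $-\infty$ if the group vanishes. Regarding $A$ as a module over $\Sym A_1$, we write
\[ t_i(A):=t_i^{\Sym A_1}(A),\qquad \reg_p(A):=\max_{0\leq i\leq p}\big(t_i(A)-i\big). \]
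If $R(Y,L)$ is generated in degree one, then $\reg_p(Y,L)=\reg_p(R(Y,L))$, and $N_p$ is the condition $\reg_p(Y,L)\leq1$.

\begin{definition}
A graded surjection $A\to A'$ is \defn{linear} if $t_i^A(A')\leq i$ for all $i$. Equivalently, $A'$ has a free resolution over $A$ whose $i$th term is a sum of copies of $A(-i)$. The algebra $A$ is \defn{Koszul} if $A\to\kk$ is linear.
\end{definition}

The next two lemmas are standard; compare \cite{BCR}.

\begin{lemma}\label{lem:complex}
If $\dots\to N_1\to N_0\to N\to0$ is an exact sequence of finitely generated graded $A$-modules, then
\[ t_i^A(N)\leq\max_{0\leq j\leq i}t_{i-j}^A(N_j). \]
\end{lemma}

\begin{proof}
Let $N'$ be the kernel of $N_0\to N$. The long exact sequence for $\Tor$ gives $t_i^A(N)\leq\max(t_i^A(N_0),t_{i-1}^A(N'))$. Apply induction on $i$ to the resolution $\dots\to N_2\to N_1$ of $N'$.
\end{proof}

\begin{lemma}\label{lem:transfer}
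If $A\to A'$ is linear, then $\reg_p(A')\leq\reg_p(A)$ for all $p$.
\end{lemma}

\begin{proof}
Let $T=\Sym A_1$. View the linear resolution of $A'$ over $A$ as an exact sequence of $T$-modules. Lemma \ref{lem:complex} gives
\[ t_i^T(A')\leq\max_{0\leq j\leq i}\big(j+t_{i-j}(A)\big)\leq i+\reg_i(A). \]
Let $E$ be the kernel of $A_1\to A'_1$ and let $T'=\Sym A'_1$. Splitting $A_1\to A'_1$ identifies $T$ with $T'\otimes\Sym E$, where $E$ acts on $A'$ by zero. Hence
\[ \Tor^T(A',\kk)\cong\Tor^{T'}(A',\kk)\otimes\textstyle\bigwedge E, \]
and so $t_i(A')\leq t_i^T(A')$.
\end{proof}

We also need a bound due to Backelin and Kempf.

\begin{theorem}[{\cite{Kem}; see also \cite{ACI}}]\label{thm:2i}
If $A$ is Koszul, then $t_i(A)\leq2i$ for all $i$.
\end{theorem}

\section{Flag and Schubert varieties}\label{sec:flag}

Here we realize $R(X,L_\lambda)$ as a linear quotient of the section ring of a product of projective spaces. The method follows Conca--Herzog--Trung--Valla \cite{CHTV}, who studied diagonals of bigraded algebras, and \cite[\S5]{BCR}, which treats a single grading. The characteristic is arbitrary.

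\subsection{Diagonals of polynomial rings}

Let $S$ be an $\NN^r$-graded polynomial ring in finitely many variables, each having as its degree one of the standard basis vectors $\epsilon_1,\dots,\epsilon_r$. Fix $\bd=(d_1,\dots,d_r)$ with all $d_c\geq1$. The \defn{diagonal} of an $\NN^r$-graded $S$-module $M$ is
\[ M^{(\bd)}:=\bigoplus_{n\geq0}M_{n\bd}, \]
graded by $n$. This is an exact functor to graded modules over $A:=S^{(\bd)}$, and $A$ is generated in degree one.

For an ideal $J\subseteq S$ generated by a set of variables, and for $\be\in\NN^r$, define the graded $A$-module
\[ N(J,\be):=\bigoplus_{n\geq0}(S/J)_{n\bd+\be}. \]

\begin{lemma}\label{lem:modules}
For all $J$, $\be$ and $i$, we have $t_i^A(N(J,\be))\leq i$.
\end{lemma}

\begin{proof}
We use two filtrations.

\emph{Reduction to $\be=0$.} Suppose $e_c>0$. Let $x_1,\dots,x_s$ be the variables of degree $\epsilon_c$ that are not in $J$, and put $J_l=J+(x_1,\dots,x_l)$. Multiplication by $x_l$ gives exact sequences
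\[ 0\to N(J_{l-1},\be-\epsilon_c)\to N(J_{l-1},\be)\to N(J_l,\be)\to0. \]
Every monomial of degree $n\bd+\be$ involves a variable of degree $\epsilon_c$, so $N(J_s,\be)=0$. By induction on $e_1+\dots+e_r$, the module $N(J,\be)$ has a finite filtration whose quotients are modules $N(J',0)$, with no shift in degree.

\emph{The first syzygies of $N(J,0)$.} Now write $J=(y_1,\dots,y_s)$ and put $I_l=(y_1,\dots,y_l)$. The kernel of the surjection $A\to N(J,0)$ is filtered by the diagonals of the $I_l$. If $y_l$ has degree $\epsilon_c$, then $I_l/I_{l-1}\cong(S/I_{l-1})(-\epsilon_c)$. The diagonal of this module is
\[ \bigoplus_{n\geq1}(S/I_{l-1})_{n\bd-\epsilon_c}=N(I_{l-1},\bd-\epsilon_c)(-1), \]
and $\bd-\epsilon_c\in\NN^r$.

Let $\tau_i$ be the supremum of $t_i^A(N(J,\be))$ over all $J$ and $\be$. By the first filtration, it suffices to take $\be=0$ in this supremum. Thus $\tau_0=0$, and the second filtration gives $\tau_i\leq\tau_{i-1}+1$ for $i\geq1$.
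\end{proof}

\begin{corollary}\label{cor:shift}
Let $\ba\in\NN^r$ and $m=\max_c\lceil a_c/d_c\rceil$. Then $t_i^A\big(S(-\ba)^{(\bd)}\big)\leq i+m$.
\end{corollary}

\begin{proof}
The vector $n\bd-\ba$ lies in $\NN^r$ exactly when $n\geq m$. Therefore $S(-\ba)^{(\bd)}=N(0,m\bd-\ba)(-m)$.
\end{proof}

\subsection{Diagonals of Koszul algebras}

\begin{proposition}\label{prop:diagonal}
Let $R$ be an $\NN^r$-graded algebra that is Koszul for the total degree. Let $S$ be the symmetric algebra on its part of total degree one. If every $d_c\geq2$, then $S^{(\bd)}\to R^{(\bd)}$ is linear.
\end{proposition}

\begin{proof}
Take the minimal $\NN^r$-graded free resolution $F_\bullet$ of $R$ over $S$. By Theorem \ref{thm:2i}, each summand $S(-\ba)$ of $F_j$ has $a_1+\dots+a_r\leq2j$. Since $d_c\geq2$, we have $\lceil a_c/d_c\rceil\leq j$ for every $c$. With $A=S^{(\bd)}$, Corollary \ref{cor:shift} then gives
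\[ t_{i-j}^A\big(F_j^{(\bd)}\big)\leq(i-j)+j=i. \]
The complex $F_\bullet^{(\bd)}$ resolves $R^{(\bd)}$, so Lemma \ref{lem:complex} gives $t_i^A(R^{(\bd)})\leq i$.
\end{proof}

\subsection{Proofs of Theorems \ref{main:flag} and \ref{main:compare}}

The geometric input is the following theorem of Inamdar--Mehta and Bezrukavnikov, in the multigraded form given by Brion--Kumar.

\begin{theorem}[{\cite{IM,Bez}, \cite[\S1.5, \S3.5]{BK}}]\label{thm:koszul}
Let $X\subseteq G/P$ be a Schubert variety, and let $L_1,\dots,L_r$ be globally generated line bundles on $G/P$. Then
\[ \bigoplus_{\ba\in\NN^r}H^0(X,L_1^{a_1}\otimes\dots\otimes L_r^{a_r}) \]
is generated in total degree one and is Koszul. Moreover, for $L$ ample on $G/P$, the restriction $R(G/P,L)\to R(X,L)$ is a linear surjection.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main:compare}]
Let $R$ be the ring of Theorem \ref{thm:koszul} for $L_c=L_{\omega_c}$, and let $S$ be as in Proposition \ref{prop:diagonal}. Then $R^{(\bd)}=R(X,L_\lambda)$ and $S^{(\bd)}=R(\PP,\cO(d_1,\dots,d_r))$. Apply Proposition \ref{prop:diagonal} and Lemma \ref{lem:transfer}.
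\end{proof}

\begin{proof}[Proof of Theorem \ref{main:flag}]
By Theorem \ref{thm:koszul} with $r=1$, the ring $R(X,L_\lambda)$ is generated in degree one and is Koszul. It is therefore quadratic, which settles $d=1$. For $d\geq2$, combine Theorem \ref{main:compare} with Theorem \ref{thm:prior}.
\end{proof}

\section{Linear resolutions from log canonical pairs}\label{sec:lc}

From now on $\kk=\CC$. In this section and the next, $X=G/B$. Let $\rho$ be the sum of the fundamental weights, so that $\cO(-K_X)=L_{2\rho}$.

As in \cite{IM,Bez}, we build linear resolutions from a chain of diagonals in $X^m$. Those papers use a Frobenius splitting, which requires a single anticanonical divisor to account for both the subvariety and the diagonals. Our subvarieties need a whole anticanonical divisor on their own. We replace the splitting by a vanishing theorem that allows a larger divisor, and the excess is the reason for the hypothesis $d\geq2$. Singular divisors along diagonals were used in a related way for abelian varieties by Lazarsfeld--Pareschi--Popa \cite{LPP}.

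\subsection{Log canonical pairs}

Let $Z$ be a smooth variety and $\Delta$ an effective divisor on it. Choose a log resolution $\pi\colon Z'\to Z$ and write $K_{Z'}+\Delta'=\pi^*(K_Z+\Delta)$. The pair $(Z,\Delta)$ is \defn{log canonical} if all coefficients of $\Delta'$ are at most $1$. A \defn{center} of such a pair is the image of an irreducible component of an intersection of coefficient-one components of $\Delta'$. We count $Z$ itself as a center. These notions do not depend on $\pi$.

Log resolutions are compatible with products, smooth pullback, and restriction to open sets. This gives the following facts.

\begin{lemma}\label{lem:lc}
\begin{enumerate}
\item A product of log canonical pairs is log canonical, and a product of centers is a center.
\item Let $f\colon\widetilde Z\to Z$ be smooth. If $(Z,\Delta)$ is log canonical, then so is $(\widetilde Z,f^*\Delta)$, and its centers are the components of the preimages of centers. If $f$ is surjective and $(\widetilde Z,f^*\Delta)$ is log canonical, then so is $(Z,\Delta)$.
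\item Log canonicity is Zariski local. Whether an irreducible closed set is a center can be checked on any open set that meets it.
\end{enumerate}
\end{lemma}

\begin{theorem}[{Ambro, Fujino; \cite{Amb}, \cite[Theorem 11.1]{Fuj}}]\label{thm:vanishing}
Let $(Z,\Delta)$ be log canonical, and let $\pi\colon Z\to U$ be a projective morphism of varieties. Let $\cJ$ be the ideal sheaf of a reduced union of centers. If $\mathcal L$ is a line bundle such that $\mathcal L(-K_Z-\Delta)$ is $\pi$-ample, then $R^i\pi_*(\cJ\otimes\mathcal L)=0$ for all $i>0$.
\end{theorem}

\subsection{Schubert boundaries}

Let $\partial X$ be the sum of the Schubert divisors, so that $\cO(\partial X)=L_\rho$. The \defn{double Schubert varieties} are
\[ \Omega_w:=\{(gB,hB):g^{-1}h\in\overline{BwB}\}\subseteq X\times X, \]
and $\Omega_e$ is the diagonal. Let $\partial\Omega$ be the sum of those of codimension one. It meets each fiber of either projection in a translate of $\partial X$, so
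\begin{equation}\label{eq:class}
\cO(\partial\Omega)\cong L_\rho\boxtimes L_\rho.
\end{equation}

The next lemma is well known; see \cite{AS,KS}.

\begin{lemma}\label{lem:schubert}
The pair $(X,\partial X)$ is log canonical, and every Schubert variety is a center.
\end{lemma}

\begin{proof}
Let $\pi\colon Z\to X$ be the Bott--Samelson resolution for a reduced word of the longest element. Its boundary $\partial Z$ is a reduced simple normal crossing divisor with $\pi_*\partial Z=\partial X$, and $\pi$ maps $Z\setminus\partial Z$ isomorphically onto the open cell. By \cite[\S2.2]{BK}, $\cO(K_Z+\partial Z)\cong\pi^*L_{-\rho}$. Thus $K_Z+\partial Z-\pi^*(K_X+\partial X)$ is exceptional and linearly equivalent to zero, so it is zero. This proves log canonicity. Each $X^w$ is the image of the intersection of boundary components indexed by the letters omitted from a reduced subword for $w$.
\end{proof}

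\begin{lemma}\label{lem:link}
Let $(Z,\Gamma)$ be log canonical, let $f\colon Z\to X$ be a morphism, and let $q\colon Z\times X\to Z$ be the projection. Then
\[ \big(Z\times X,\ q^*\Gamma+(f\times\mathrm{id})^*\partial\Omega\big) \]
is log canonical. Its centers include $C\times X$ for each center $C$ of $(Z,\Gamma)$, and $(f\times\mathrm{id})^{-1}(\Omega_w)$ for each $w\in W$.
\end{lemma}

\begin{proof}
The bundle $G\to X$ is Zariski locally trivial. By Lemma \ref{lem:lc}(3), we may therefore assume that $f$ lifts to $\tilde f\colon Z\to G$. The automorphism $(z,x)\mapsto(z,\tilde f(z)x)$ carries the product of $(Z,\Gamma)$ and $(X,\partial X)$ to the displayed pair. It preserves $C\times X$ and carries $Z\times X^w$ to $(f\times\mathrm{id})^{-1}(\Omega_w)$. Now use Lemmas \ref{lem:lc}(1) and \ref{lem:schubert}.
\end{proof}

\subsection{Chains of diagonals}

We work in a family and impose log canonicity only on the total space. The individual fibers may have much worse singularities.

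\begin{proposition}\label{prop:linear}
Let $U$ be a smooth variety. Let $(U\times X,\Delta)$ be a log canonical pair such that $\cO(\Delta)$ restricts to $L_{2\rho}$ on each fiber over $U$. Let $\cY$ be a reduced union of centers that is flat over $U$, and let $Y\subseteq X$ be a nonempty scheme-theoretic fiber of $\cY$ over a closed point.

If $d(\lambda)\geq2$, then $R(X,L_\lambda)\to R(Y,L_\lambda)$ is a linear surjection.
\end{proposition}

\begin{proof}
Write $L=L_\lambda$ and $A=R(X,L)$. For $m\geq1$, give $U\times X^m$ coordinates $(u,x_1,\dots,x_m)$. Let $\cZ_m$ be the reduced union of the closed sets
\[ \{(u,x_1)\in\cY\},\quad\{x_1=x_2\},\quad\dots,\quad\{x_{m-1}=x_m\}, \]
and let $\cJ_m$ be its ideal sheaf. For $n\geq1$, put $L_{m,n}=L^{\boxtimes(m-1)}\boxtimes L^n$. We use the same symbol for its pullback to $U\times X^m$.

\emph{Vanishing on the total space.} Let $\Delta_m$ be the sum of the pullback of $\Delta$ along $(u,x_1)$ and the pullbacks of $\partial\Omega$ along $(x_j,x_{j+1})$ for $1\leq j<m$. Apply Lemma \ref{lem:link} repeatedly, each time with $f$ the last coordinate. It shows that $(U\times X^m,\Delta_m)$ is log canonical and that $\cZ_m$ is a union of its centers.

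By \eqref{eq:class}, the restriction of $\cO(K_{U\times X^m}+\Delta_m)$ to a fiber $X^m$ is trivial for $m=1$. For $m\geq2$ it is
\[ L_\rho\boxtimes\cO\boxtimes\dots\boxtimes\cO\boxtimes L_{-\rho}. \]
Since $d(\lambda)\geq2$, the bundle $L_{\lambda-\rho}$ is ample. Hence $L_{m,n}(-K_{U\times X^m}-\Delta_m)$ is ample relative to the projection $\pi\colon U\times X^m\to U$. Theorem \ref{thm:vanishing} gives
\begin{equation}\label{eq:relative}
R^i\pi_*(\cJ_m\otimes L_{m,n})=0\qquad(i,m,n\geq1).
\end{equation}

\emph{Passing to the fiber.} Let $q\colon U\times X^{m+1}\to U\times X^m$ forget the last coordinate, and let $\delta$ be its section $x_{m+1}=x_m$. Then $q^*\cJ_m$ is the ideal of $\cZ_m\times X$. Restriction to the section maps it onto $\delta_*\cJ_m$. The kernel is its intersection with the ideal of the section, which is $\cJ_{m+1}$. So we have an exact sequence
\begin{equation}\label{eq:ideals}
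0\to\cJ_{m+1}\to q^*\cJ_m\to\delta_*\cJ_m\to0.
\end{equation}
The sheaf $\cJ_1$ is flat over $U$, because $\cO_\cY$ is. By \eqref{eq:ideals} and induction, every $\cJ_m$ is flat over $U$.

Let $J_m$ be the restriction of $\cJ_m$ to the fiber $X^m$ over the point defining $Y$. By flatness, $J_1$ is the ideal sheaf of $Y$, and \eqref{eq:ideals} remains exact on this fiber. Cohomology and base change, applied to \eqref{eq:relative} by descending induction on $i$, gives
\begin{equation}\label{eq:fiber}
H^i(X^m,J_m\otimes L_{m,n})=0\qquad(i,m,n\geq1).
\end{equation}

\emph{The resolution.} Define
\[ M_m:=\bigoplus_{n\geq1}H^0(X^m,J_m\otimes L_{m,n}), \]
with the $n$th summand in degree $m-1+n$. This is a graded $A$-module through the last factor. Let $V_m$ be its lowest piece, in degree $m$, viewed as an ungraded vector space. The case $m=1$ of \eqref{eq:fiber} gives an exact sequence
\begin{equation}\label{eq:first}
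0\to M_1\to A\to R(Y,L)\to0.
\end{equation}
We claim that multiplication gives exact sequences of graded $A$-modules
\begin{equation}\label{eq:step}
0\to M_{m+1}\to V_m\otimes A(-m)\to M_m\to0.
\end{equation}
In degrees at most $m$ this is immediate. In degree $m+n$ with $n\geq1$, restrict \eqref{eq:ideals} to the fiber, tensor with $L_{m+1,n}$, and take global sections. The first term becomes the degree $m+n$ part of $M_{m+1}$. The second becomes $V_m\otimes A_n$, by the K\"unneth formula. Since $\delta^*L_{m+1,n}=L_{m,n+1}$, the third becomes the degree $m+n$ part of $M_m$. The sequence is exact on the right by \eqref{eq:fiber}, which proves the claim.

Splicing \eqref{eq:first} and \eqref{eq:step} yields the linear resolution
\[ \dots\to V_2\otimes A(-2)\to V_1\otimes A(-1)\to A\to R(Y,L)\to0. \qedhere \]
\end{proof}

\begin{remark}
The hypothesis $d(\lambda)\geq2$ cannot be dropped. Take $U$ a point, $X=\PP^1$, $\Delta=Y=\{0,\infty\}$ and $L=\cO(1)$. The ideal of $Y$ is then generated by a quadric.
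\end{remark}

\section{Richardson and Lusztig varieties}\label{sec:sub}

It remains to find the pairs to which Proposition \ref{prop:linear} applies.

\subsection{Unions of Richardson varieties}

Let $\partial_-X$ be the sum of the opposite Schubert divisors. The log canonicity in the next lemma is known \cite{KS}; we include a short argument that also identifies the centers we need.

\begin{lemma}\label{lem:richardson}
The pair $(X,\partial X+\partial_-X)$ is log canonical, and every Richardson variety is a center.
\end{lemma}

\begin{proof}
Consider
\[ f\colon B\times B_-\times X\to X\times X,\qquad(b,b_-,x)\mapsto(bx,b_-x). \]
Its differential at $(1,1,x)$ is surjective, because $\mathfrak b+\mathfrak b_-=\mathfrak g$ and $G$ acts transitively on $X$. By equivariance, $f$ is smooth. The product of $(X,\partial X)$ and $(X,\partial_-X)$ is log canonical with centers $X^v\times X_u$, by Lemmas \ref{lem:schubert} and \ref{lem:lc}(1). Its boundary pulls back to $B\times B_-\times(\partial X+\partial_-X)$, and $X^v\times X_u$ pulls back to $B\times B_-\times X_u^v$. Apply Lemma \ref{lem:lc}(2), first to $f$ and then to the projection onto $X$.
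\end{proof}

\subsection{The family of Lusztig varieties}

We view $\cY_w(g)$ as the intersection of $\Omega_w$ with the graph of $g$, as in Knutson--Sanchez--Sherman-Bennett \cite[\S2]{KSS}. As in that paper, flatness will come from the Cohen--Macaulay property. Let
\[ \sigma\colon G\times X\to X\times X,\qquad(g,x)\mapsto(x,gx), \]
and put $\cY_w=\sigma^{-1}(\Omega_w)$. The fiber of $\cY_w$ over $g\in G$ is the scheme $\cY_w(g)$.

\begin{lemma}\label{lem:lusztig}
\begin{enumerate}
\item The pair $(G\times X,\sigma^*\partial\Omega)$ is log canonical, and $\cY_w$ is a center.
\item The bundle $\cO(\sigma^*\partial\Omega)$ restricts to $L_{2\rho}$ on each $\{g\}\times X$.
\item The set $U_w=\{g\in G:\dim\cY_w(g)=\ell(w)\}$ is open, and $\cY_w$ is reduced and flat over $U_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\sigma$ is a locally trivial bundle with fiber $B$, so it is smooth. Apply Lemma \ref{lem:link} with $Z=X$, $\Gamma=0$ and $f=\mathrm{id}$. It shows that $(X\times X,\partial\Omega)$ is log canonical with $\Omega_w$ as a center. Lemma \ref{lem:lc}(2) now gives (1).

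By \eqref{eq:class}, the restriction in (2) is $L_\rho\otimes g^*L_\rho\cong L_{2\rho}$.

Schubert varieties are Cohen--Macaulay \cite[\S3.4]{BK}, and $\Omega_w$ is a bundle over $X$ with fiber $X^w$. Hence $\cY_w$ is integral and Cohen--Macaulay, of dimension $\dim G+\ell(w)$. The map $\cY_w\to G$ is proper. It is surjective, because every $g$ fixes a point of $X$. All its fibers therefore have dimension at least $\ell(w)$, and $U_w$ is open by semicontinuity. Over $U_w$ we have a map from a Cohen--Macaulay variety to a smooth variety with fibers of the expected dimension, and such a map is flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:sub}]
In case (1), take $U$ to be a point and $\Delta=\partial X+\partial_-X$. In case (2), take $U=U_w$ and let $\Delta$ be the restriction of $\sigma^*\partial\Omega$. Lemmas \ref{lem:richardson} and \ref{lem:lusztig} verify the hypotheses of Proposition \ref{prop:linear}. Thus $R(X,L_\lambda)\to R(Y,L_\lambda)$ is a linear surjection. Lemma \ref{lem:transfer} gives the inequality, and Theorem \ref{main:flag}(2) then gives $N_{d+1}$.
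\end{proof}

\subsection{Hessenberg varieties}

Let $h\colon\{1,\dots,n\}\to\{1,\dots,n\}$ be weakly increasing, with $h(j)>j$ for $j<n$. For an $n\times n$ matrix $M$, the \defn{Hessenberg variety} $\Hess(M,h)$ consists of the complete flags with $MF_j\subseteq F_{h(j)}$ for all $j$. Taking $M$ regular nilpotent and $h(j)=j+1$ for $j<n$ gives the Peterson variety.

\begin{corollary}\label{cor:hess}
If $M$ is regular and $d=d(\lambda)\geq2$, then $L_\lambda$ satisfies $N_{d+1}$ on $\Hess(M,h)$.
\end{corollary}

\begin{proof}
Let $H$ be the space of matrices whose $(i,j)$ entry vanishes for $i>h(j)$. The scheme $H\cap SL_n$ is integral and stable under $B\times B$. It therefore equals $\overline{BwB}$ for some $w$, and $\ell(w)=\sum_j(h(j)-j)$. Choose scalars $a$ and $b\neq0$ such that $g=aI+bM$ lies in $SL_n$. Since $I\in H$, the conditions $x^{-1}gx\in H$ and $x^{-1}Mx\in H$ define the same subscheme of $SL_n/B$. For regular $M$, this scheme is reduced of dimension $\sum_j(h(j)-j)$ \cite{AFZ}. So $\Hess(M,h)=\cY_w(g)$, and Theorem \ref{main:sub}(2) applies.
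\end{proof}

\section{On the exact index}\label{sec:index}

The \defn{Green--Lazarsfeld index} of $(Y,L)$ is the supremum of the $p$ for which $N_p$ holds. By Theorem \ref{thm:koszul} and Lemma \ref{lem:transfer}, the index of $G/P$ is at most that of any of its Schubert varieties. Two known cases are useful here. The index of $(\PP^2,\cO(a))$ is $3a-3$ for $a\geq3$ \cite{OP}. The index of $(\PP^1\times\PP^1,\cO(a,b))$ is $2a+2b-3$ for $a,b\geq2$ \cite{GP}.

In particular, suppose $d(\lambda)\geq2$ and that $i,j\leq r$ are distinct nonadjacent nodes of the Dynkin diagram. The Schubert surface for $s_is_j$ is $\PP^1\times\PP^1$, so
\[ d(\lambda)+1\ \leq\ \operatorname{index}(G/P,L_\lambda)\ \leq\ 2d_i+2d_j-3. \]
Thus linear growth in Theorem \ref{main:flag} is the best possible.

\begin{example}
Let $G$ have rank at least $3$. Then the anticanonical embedding of $G/B$ has index exactly $5$. The upper bound is the one just given, since the diagram has two nonadjacent nodes. For the lower bound, quadratic Veronese embeddings satisfy $N_5$ in characteristic zero \cite{JPW}. Apply Proposition \ref{prop:diagonal} to $R(G/B,L_\rho)$ with $r=1$ and $\bd=(2)$, followed by Lemma \ref{lem:transfer}. By Theorem \ref{main:sub}, every union of Richardson varieties and every Lusztig variety of the expected dimension also satisfies $N_5$ in this embedding.
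\end{example}

We expect surfaces to account for the first nonlinear syzygy once the degrees are at least $3$.

\begin{conjecture}
Let $\kk=\CC$, $\dim G/P\geq2$ and $d(\lambda)\geq3$. Then the index of $(G/P,L_\lambda)$ is the least index of a two-dimensional Schubert variety in $G/P$.
\end{conjecture}

For projective space this is the statement proposed by Ottaviani--Paoletti \cite{OP}. By Theorem \ref{main:compare}, their statement implies ours for every $G/P$ of Picard rank one that contains a Schubert plane of degree one.

\end{document}
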